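# Global energy-conserving weak solutions of the multidimensional pressureless Euler equations for arbitrary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, we prove that the pressureless Euler system, with or without a regular interaction potential, has a global weak solution for every initial measure and velocity with finite second moments. The solution has no defect measure and conserves energy. If the data have finite third moments, it also satisfies the local energy identity. We obtain global energy-conserving solutions for all finite-energy periodic data for two further systems: the gravitational Euler–Poisson system in three dimensions, and isentropic gas dynamics.

## 1. Introduction

The pressureless Euler system is
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)=\rho F,\qquad F=-\nabla W*\rho. \tag{1}$$
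As in Hynd [1], a *weak solution* is a narrowly continuous curve of probability measures $\rho_t$ and a Borel field $v$ with two properties. First, $\int_0^T\!\int|v|^2d\rho_tdt<\infty$ for all $T$. Second, for all test functions compactly supported in $[0,\infty)\times\mathbb R^d$,
$$\int_0^\infty\!\!\int(\partial_t\varphi+v\cdot\nabla\varphi)\,d\rho_tdt+\int\varphi(0)\,d\rho_0=0,$$
$$\int_0^\infty\!\!\int(v\cdot\partial_t\psi+v\otimes v:\nabla\psi+F\cdot\psi)\,d\rho_tdt+\int v_0\cdot\psi(0)\,d\rho_0=0 .$$
The energy is $E(t)=\frac12\int|v|^2d\rho_t+\frac12\iint W(x-y)\,d\rho_td\rho_t$, and $E_0$ is the energy of the data. The local energy identity is
$$\partial_t(\rho|v|^2)+\operatorname{div}(\rho|v|^2v)=2\rho\,v\cdot F. \tag{2}$$
The usual entropy condition of gas dynamics is (2) with "$\le$".

### Previous results

For $d=1$ there is a general existence theory based on sticky particles [1–4]. In particular, [1] gives solutions with nonincreasing energy for semiconvex $W\in C^1$ and for gravity. This theory relies on the ordering of the line. For $d\ge2$, the best results I know are the following.

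* Bressan and Nguyen [5] showed that sticky solutions can fail to exist, even locally in time.
* Cavalletti, Sedjro and Westdickenberg [6] constructed measure-valued solutions for general data.
* Bianchini and Daneri [7] obtained sticky solutions when $W=0$ for a comeager set of data. For those data, no trajectories meet.
* Carrillo, Feireisl, Gwiazda and Świerczewska-Gwiazda [8] constructed weak solutions for smooth positive periodic data, without an energy inequality. They obtained the inequality for specially constructed initial velocities.
* For pressureless Euler–Poisson, Tadmor and Wei [9] treated symmetric, essentially one-dimensional flows, and asked about the multidimensional case.

With pressure, global admissible solutions were known for dense sets of data, by Chen, Vasseur and Yu [10] and Boutros and Markfelder [11]. For the incompressible equations on the torus, existence with $E(t)\le E_0$ for all $L^2$ data was proved very recently in [12].

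### New results

**Theorem 1.** *Let $d\ge2$, and let $W\in C^2(\mathbb R^d)$ be even with bounded Hessian; $W=0$ is allowed. Let $\rho_0$ be any probability measure and $v_0$ any Borel field with $\int(|x|^2+|v_0|^2)\,d\rho_0<\infty$. Then (1) has a weak solution on $[0,\infty)\times\mathbb R^d$, with second moments locally bounded in time, such that:*

1. *$E(t)=E_0$ for almost every $t$.*
2. *If $\int(|x|^3+|v_0|^3)\,d\rho_0<\infty$, then $\int_0^T\!\int|v|^3d\rho_tdt<\infty$ for all $T$, and (2) holds on $[0,\infty)\times\mathbb R^d$ with initial value $\rho_0|v_0|^2$.*
3. *The solution follows Newton's equations up to a time $T_*\in[0,\infty]$, which is at least the lifespan of any solution with Lipschitz velocity. If $T_*<\infty$, the density is continuous and positive for $t>T_*$, and there are infinitely many such solutions.*

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. On $\mathbb T^3$, let $-\Delta G=\delta_0-1$ and $\int G=0$. Gravity corresponds to $W=-G$.

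**Theorem 2.** *Let $W=-G$. Let $\rho_0$ be any probability measure on $\mathbb T^3$ with $\iint G(x-y)\,d\rho_0d\rho_0<\infty$, and let $v_0\in L^2(\rho_0)$. Then (1) has a global weak solution with $E(t)=E_0$ for almost every $t$. For $t>0$, its density is smooth and positive and (2) holds. Its potential energy is continuous at $t=0$. There are infinitely many such solutions whose densities are pairwise different at every $t>0$.*

In particular, weak–strong uniqueness fails for gravity, even for the uniform state at rest. It is known to hold for the repulsive sign [8, 13].

**Theorem 3.** *Let $d\in\{2,3\}$, $\kappa>0$ and $1<\gamma\le1+2/d$. Consider (1) on $\mathbb T^d$ with $\rho F$ replaced by $-\nabla(\kappa\rho^\gamma)$, and with energy $E=\int\frac12\rho|v|^2+\frac\kappa{\gamma-1}\rho^\gamma$. Every finite-energy datum, with vacuum allowed, has a global weak solution with $E(t)=E_0$ for almost every $t$.*

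These are existence theorems. The solutions are not sticky in general, and by [5] stickiness cannot be required for all data. Theorem 3 asserts only the total energy balance.

### Method

Convex integration turns a continuous flow with positive "temperature" into a weak solution (Section 2). The difficulty is to reach such a flow from arbitrary data without creating energy.

In Theorem 1, Newton's equations already give a weak solution until streams of different velocity overlap. From then on, friction between the streams releases energy, which pays for random kicks that regularize the flow. The kicks might destroy the later overlaps on which the construction depends. Nor can one average different solutions, since the force is quadratic in $\rho$. The key estimate (9) shows that a kick of size $\eta$ preserves an amount of overlap that is independent of $\eta$.

In Theorem 2 the energy comes from small gravitationally bound clumps. In Theorem 3 it comes from restarting and averaging dissipative solutions.

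## 2. From subsolutions to solutions

Let $S$ be a symmetric matrix field. Call $(\rho,m,S)$ *strict* if $\rho>0$ and $S-m\otimes m/\rho$ is positive definite everywhere. A *subsolution* of (1) is a solution of
$$\partial_t\rho+\operatorname{div}m=0,\qquad \partial_tm+\operatorname{div}S=\rho F, \tag{3}$$
with $F=-\nabla W*\rho$. Its energy is $\mathcal E=\frac12\int\operatorname{tr}S+\frac12\iint W\,d\rho\,d\rho$. The relaxed form of (2) is
$$\partial_t\operatorname{tr}S+\operatorname{div}q=2m\cdot F. \tag{4}$$
We keep $\rho$, and hence $F$, fixed. To $(m,S,q)$ we add solutions $(w,U,r)$, with $U$ symmetric, of
$$\operatorname{div}w=0,\qquad\partial_tw+\operatorname{div}U=0,\qquad\partial_t\operatorname{tr}U+\operatorname{div}r=0. \tag{5}$$
A smooth compactly supported solution of (5) will be called a *wave*. Every wave has $\int w\,dx=0$ and $\int\operatorname{tr}U\,dx=0$ at each time.

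The method of this section is due to De Lellis and Székelyhidi [14]; see also [15]. The energy flux was included in the scheme in [16, 17]. We prove a version with an $L^3$ estimate, which we need at $t=T_*$.

**Proposition 4.** *Let $d\ge2$, and let $\Omega=(T_0,\infty)\times\mathbb R^d$ or $(T_0,\infty)\times\mathbb T^d$. Let $(\rho,m,S)$ be continuous and strict on $\Omega$, with $\rho$ and $\operatorname{tr}S$ integrable on each strip $\{t<T\}$. Let $q\in L^1_{\rm loc}(\Omega)$. Then there are infinitely many $v\in L^3_{\rm loc}(\Omega)$ such that*
$$(w,U,r)=(\rho v-m,\ \rho v\otimes v-S,\ \rho|v|^2v-q)$$
*solves (5) in $\Omega$ and has the following properties.*

*(a) The fields $w$ and $U$ are integrable on strips, and $\int\operatorname{tr}U\,dx=0$ for almost every $t$. After extension by zero, the first two equations of (5) hold across $t=T_0$.*

*(b) If $q$ and $\rho^{-1/2}(\operatorname{tr}S)^{3/2}$ are integrable on strips, then so is $\rho|v|^3$, and the third equation also holds across $t=T_0$.*

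**Proof.** Put $\zeta(a)=(a,a\otimes a,|a|^2a)$ for $a\in\mathbb R^d$.

*Step 1: localized plane waves.* Let $(\bar w,\bar U,\bar r)=\zeta(a)-\zeta(b)$. Choose a unit vector $\xi\perp a-b$, and put
$$c=a\cdot\xi,\qquad n=(-c,\xi),\qquad e=(0,\xi),\qquad \bar M=\begin{pmatrix}0&\bar w^T\\ \bar w&\bar U\end{pmatrix}.$$
Then $\bar Mn=0$, $e\cdot n=1$ and $\bar r\cdot\xi=c\operatorname{tr}\bar U$. With $\nabla$ denoting the space-time gradient in this step, define for a scalar function $f$
$$M[f]=\bar M\,\partial_e^2f-e\otimes\bar M\nabla\partial_ef-\bar M\nabla\partial_ef\otimes e+(\bar M:\nabla^2f)\,e\otimes e .$$
This matrix is symmetric and divergence free in space-time, and its upper left entry is zero. So its blocks $(w,U)$ solve the first two equations of (5).

Every term of $M[f]$ contains a spatial derivative. Hence $\operatorname{tr}U=\operatorname{div}_x(B\nabla f)$ for a constant matrix $B$. Taking $f$ to be a function of $n\cdot(t,x)$ shows that $\xi\cdot Bn=\operatorname{tr}\bar U$. Thus $r_0=\bar r-cBn$ is orthogonal to $\xi$. The third equation of (5) holds with
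$$r=-\partial_tB\nabla f+r_0\,\partial_e^2f-\xi\,(r_0\cdot\nabla_x)\partial_ef .$$
Let $h$ be smooth and periodic with mean zero, let $h_2$ be periodic with $h_2''=h$, and let $\phi\in C_c^\infty$. The choice $f=k^{-2}\phi\,h_2(k\,n\cdot(t,x))$ gives a wave supported in $\operatorname{supp}\phi$ and equal to
$$\phi\,h(k\,n\cdot(t,x))\,(\zeta(a)-\zeta(b))+O(1/k)$$
uniformly.

*Step 2: finite velocity distributions.* Let $\nu=\sum_{i=1}^N\lambda_i\delta_{a_i}$ be a probability measure, let $\bar z=\int\zeta\,d\nu$, and let $O$ be a bounded open set. We claim that there are waves $z_k$ supported in $O$ such that:

* the distance from $\bar z+z_k$ to the convex hull of the $\zeta(a_i)$ tends to zero uniformly;
* the distribution of $\bar z+z_k$ under normalized Lebesgue measure on $O$ tends to $\zeta_\#\nu$.

The case $N=1$ is trivial. For $N>1$, form $\nu_1$ by moving the mass at $a_2$ to $a_1$, and $\nu_2$ by the reverse move. Then $\nu=\lambda\nu_1+(1-\lambda)\nu_2$, where $\lambda=\lambda_1/(\lambda_1+\lambda_2)$. The averages $\bar z_i=\int\zeta\,d\nu_i$ differ by a multiple of $\zeta(a_1)-\zeta(a_2)$.

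Use Step 1 with $h$ close to a two-valued function, and with $0\le\phi\le1$ equal to one on most of $O$. The resulting field stays arbitrarily near the segment $[\bar z_1,\bar z_2]$. It is arbitrarily near $\bar z_1$ and $\bar z_2$ on disjoint open sets of relative measure nearly $\lambda$ and $1-\lambda$. Add the waves given by induction on those two sets. This proves the claim.

*Step 3: prescribing three moments.* Let $u,g\in\mathbb R^d$ and $R>0$. There is a finitely supported probability measure $\nu$ with $\int\zeta\,d\nu=(u,u\otimes u+R,g)$ and
$$\int|a-u|^3d\nu\le C_d\,\Phi(u,R,g),\qquad \Phi:=(\operatorname{tr}R)^{3/2}+|u|\operatorname{tr}R+\big|g-|u|^2u\big| .$$
Indeed, $y=a-u$ must have mean zero, covariance $R$, and
$$\int|y|^2y\,d\nu=j:=g-|u|^2u-u\operatorname{tr}R-2Ru .$$
If $j\ne0$, put mass $\lambda=|j|/(6A^3)$ at $y=2Aj/|j|$ and mass $2\lambda$ at $y=-Aj/|j|$. These atoms have first moment zero, the required third moment, and absolute third moment $5|j|/3$. Their mass and second moment tend to zero as $A\to\infty$. For large $A$, supply the remaining mass and covariance by $d$ symmetric pairs of atoms of equal mass. The supports can be taken uniformly bounded when $(u,R,g)$ ranges over a compact set on which $R>0$.

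*Step 4: iteration on a closed cube $Q\subset\Omega$.* For a strict state $z=(m,S,q)$, write $u=m/\rho$, $R=S/\rho-u\otimes u$, and
$$\mathcal D(z)=\int_Q\rho\,\Phi(u,R,q/\rho).$$
We claim that for each $\epsilon>0$, adding a wave supported in the interior of $Q$ gives a strict state $z'$ with
$$\mathcal D(z')<\epsilon,\qquad \int_Q\rho|u'-u|^3\le C_d\mathcal D(z)+\epsilon .$$
Since $\mathcal D$ is Lipschitz in $q\in L^1(Q)$, we may assume that $q$ is continuous. Fix a small $\sigma>0$ with $R>2\sigma I$ on $Q$, and divide $Q$ into small cubes. At the centre $P$ of each, apply Step 3 to $(u,R-\sigma I,q/\rho)$, obtaining $\nu_P$. On that cube, add $\rho(P)$ times a wave from Step 2.

Take the mesh fine and then $k$ large. Then $z'/\rho$ is uniformly close to the convex hull of $\zeta(\operatorname{supp}\nu_P)$ translated by $(0,\sigma I,0)$. Hence $R'\ge\sigma I/2$. Steps 2 and 3 give the bound on $u'-u$. At $\zeta(a)+(0,\sigma I,0)$, the function $\Phi$ equals $(d\sigma)^{3/2}+d\sigma|a|$. Since $\int|a|\,d\nu_P\le(\operatorname{tr}S/\rho)^{1/2}(P)$, we obtain $\mathcal D(z')<\epsilon$ if $\sigma$ was small enough.

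Iterate with $\epsilon=8^{-j}\mathcal D(z)$ at step $j$. The velocities converge in $L^3(Q)$ to some $v$, and the states converge in $L^1(Q)$ to $\rho\zeta(v)$. Thus $(w,U,r)1_Q$ is an $L^1$ limit of waves, and
$$\int_Q\rho|v|^2=\int_Q\operatorname{tr}S,\qquad \int_Q\rho|v|^3\le C_d\int_Q\big(\rho^{-1/2}(\operatorname{tr}S)^{3/2}+|q|\big).$$

*Step 5: summation.* Tile $\Omega$ by a locally finite family of closed cubes of side at most one, and apply Step 4 on each. By the last display, the sums defining $w$ and $U$ converge in $L^1$ on strips. Under the hypotheses of (b), so does the sum defining $r$. This proves (a) and (b).

Finally, subdivide one cube more and more finely. Since $w$ has mean zero on each subcube, the resulting $\rho v$ converge weakly to $m$ there. But $\int\rho|v|^2=\int\operatorname{tr}S>\int|m|^2/\rho$ on that cube. So infinitely many of these solutions are distinct. ∎

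## 3. Proof of Theorem 1

Fix $L\ge1$ with $\|\nabla^2W\|\le L$. Let $p=3$ if the data have finite third moments, and $p=2$ otherwise. The *moments* of a random pair $(X,V)$ are the measures
$$\rho=\mathbb E[\delta_X],\qquad m=\mathbb E[V\delta_X],\qquad S=\mathbb E[V\otimes V\,\delta_X].$$
Given $(X_0,V_0)\in L^p$, Newton's equations
$$\dot{\bar X}_t=\bar V_t,\qquad \dot{\bar V}_t=-(\nabla W*\bar\rho_t)(\bar X_t),\qquad\bar\rho_t=\operatorname{law}\bar X_t,$$
form a globally Lipschitz ODE in $L^p$. Call its solution the *Newtonian flow*. Its moments solve (3) and have constant energy. If $p=3$, they solve (4) with $q=\mathbb E[|\bar V|^2\bar V\delta_{\bar X}]$.

Set $\theta(v)=v/\sqrt{1+|v|^2}$ and
$$D(t)=\mathbb E\big|\theta(\bar V_t)-\mathbb E[\theta(\bar V_t)\mid\bar X_t]\big|^2=\inf_{g\in C_b}\mathbb E|\theta(\bar V_t)-g(\bar X_t)|^2 .$$
The function $D$ is upper semicontinuous, hence measurable. Since $\theta$ is injective, $D(t)=0$ exactly when $\bar V_t$ is a function of $\bar X_t$.

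**Proposition 5.** *Let $\delta=1/(2\sqrt L)$. Suppose that $(X_0,V_0)\in L^p$ and that $D(s)>0$ for arbitrarily small $s>0$. On an enlarged probability space there is a process $(X_t,V_t)_{0\le t\le\delta}$ starting from $(X_0,V_0)$, with $\sup_t(|X_t|+|V_t|)\in L^p$, such that:*

*(a) Its moments are narrowly continuous in time, solve (3), and have constant energy. If $p=3$, they solve (4) with some $q\in L^1((0,\delta)\times\mathbb R^d)$.*

*(b) On $(0,\delta]\times\mathbb R^d$, its moments are continuous functions and are strict.*

*(c) On $[\delta/2,\delta]$, it is a Newtonian flow.*

**Proof of Theorem 1, assuming Proposition 5.** Let $X_0$ have law $\rho_0$, let $V_0=v_0(X_0)$, and set
$$T_*=\sup\{T\ge0:\ D=0\text{ a.e. on }(0,T)\}.$$
The characteristics of a solution with Lipschitz velocity form the Newtonian flow, so its lifespan is at most $T_*$.

On $(0,T_*)$, let $v$ be the space-time Radon–Nikodym derivative of $m$ with respect to $\rho$. Then $\bar V_t=v(t,\bar X_t)$ for almost every $t$. Hence $S=\rho v\otimes v$ and, when $p=3$, $q=\rho|v|^2v$. If $T_*=\infty$, we are done.

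Otherwise Proposition 5 applies at time $T_*$. By (b) and (c), it applies again at $T_*+\delta/2$, and so on. Concatenation gives a global subsolution of constant energy that is continuous and strict for $t>T_*$. Apply Proposition 4 with $T_0=T_*$, taking $q=0$ if $p=2$. If $p=3$, part (b) of that proposition applies, because Jensen's inequality gives $\int\rho^{-1/2}(\operatorname{tr}S)^{3/2}dx\le\mathbb E|V_t|^3$. ∎

### Proof of Proposition 5

**Step 1: parameters.** Choose $\delta/2=s_0>s_1>s_2>\dots\to0$ with $D(s_n)>0$ for $n\ge1$. We use positive numbers $\eta_n$ satisfying
$$\eta_1\le\tfrac12,\qquad \eta_{n+1}\le\tfrac12\min(\eta_n,\ s_{n-1}-s_n).$$
Two more smallness conditions are imposed in Step 4. Constants $C$ may depend on $d$, $L$ and $(X_0,V_0)$, but not on $n$ or on these numbers.

Put
$$J_n=[s_n,s_n+\eta_{n+1}],\qquad H(t)=\sum_{n\ge1:\ s_n<t}\eta_n .$$
Thus $H\le1$ and $H(s_n)\le2\eta_{n+1}$. Larger indices correspond to earlier times.

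Take random variables $Z_n,\tau_n,N$, independent of one another and of $(X_0,V_0)$. Here $Z_n$ has the standard Gaussian density $\Gamma$ on $\mathbb R^d$, $\tau_n$ is uniform on $J_n$, and $\mathbb P(N=n)=2^{-n}$.

**Step 2: kicked trajectories in a prescribed field.** Let $d_1$ be the 1-Wasserstein distance, and let $K=2(\sqrt d+2)$. Let $\mathcal M$ be the set of curves of probability measures on $[0,\delta]$ such that
$$d_1(\mu_t,\bar\rho_t)\le KH(t),\qquad\int|x|^2d\mu_t\le A^2,\qquad d_1(\mu_t,\mu_s)\le A|t-s| .$$
The constant $A$ is fixed below. This set is convex and is compact for uniform $d_1$ convergence. The field $F_\mu=-\nabla W*\mu$ and its $x$-derivative are jointly continuous in $(\mu,t,x)$. Also $|F_\mu(t,x)|\le C(1+|x|)$, with $C$ independent of $A$.

Given kicks with $|k_n|\le\eta_n(|Z_n|+2)$, solve
$$X_t=X_0+tV_0+\sum_n(t-\tau_n)_+k_n+\int_0^t(t-s)F_\mu(s,X_s)\,ds,$$
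and let $V=\dot X$, taken right continuous. This equation is a contraction, since $L\delta^2/2=1/8$. Moreover,
$$\sup_t(|X_t|+|V_t|)\le C\Big(1+|X_0|+|V_0|+\sum_n\eta_n|Z_n|\Big). \tag{6}$$
Fix $A$ to bound the $L^2$ norm of the right side, uniformly in the $\eta_n$. Then $\bar\rho\in\mathcal M$.

The function $e(t)=\sup_{s\le t}\mathbb E|X_s-\bar X_s|$ satisfies $e\le\frac K2H+\frac18(e+KH)$. Consequently,
$$\mathbb E|X_t-\bar X_t|\le KH(t),\qquad\mathbb E|V_t-\bar V_t|\le CH(t). \tag{7}$$
In particular, the curve of laws of $X_t$ belongs to $\mathcal M$.

Now hold all kicks except $k_j$ fixed. For $t>\tau_j$, the matrix $Y=\partial X/\partial k_j$ solves $\ddot Y=(\nabla F_\mu)Y$, with $Y(\tau_j)=0$ and $\dot Y(\tau_j)=I$. As $L\delta^2=1/4$,
$$\Big\|\frac1{t-\tau_j}\frac{\partial X_t}{\partial k_j}-I\Big\|\le\frac12,\qquad\Big\|\frac{\partial V_t}{\partial k_j}\Big\|\le2. \tag{8}$$
Hence $k_j\mapsto X_t$ is a $C^1$ diffeomorphism of $\mathbb R^d$.

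**Step 3: a density formula.** Suppose each $k_i$ is either $\eta_iZ_i$ or zero, that $k_j=\eta_jZ_j$, and that $t>\max J_j$. Let $z=z(t,y)$ be the value of $Z_j$ for which $X_t=y$, with the other random variables held fixed. Let $\Lambda$ be a random weight, and let $\phi$ be continuous with at most quadratic growth. By a change of variables, $\mathbb E[\Lambda\phi(V_t)\delta_{X_t}]$ has density
$$y\longmapsto\mathbb E\left[\frac{\Lambda\,\phi(V_t)\,\Gamma(Z_j)}{|\det(\partial X_t/\partial Z_j)|}\bigg|_{Z_j=z(t,y)}\right]. \tag{$*$}$$

Assume that $\Lambda$ is continuous in $Z_j$ and that $0<\Lambda\le e^{2|Z_N|}$. Then this density is continuous in $(t,y)$. Indeed, the integrand is continuous at $(t,y)$ unless $t$ is one of the $\tau_i$, which has probability zero. By (8), the determinant is bounded below locally uniformly in $t$. The factor $\Gamma(z)$ absorbs all growth in $z$, so (6) gives an integrable majorant. When $\Lambda=1$, the same argument gives joint continuity in $(\mu,t,y)$.

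Let $(X^n,V^n)$ be the process with kicks $\eta_jZ_j$ for $j>n$ and no others. For $\tau\in J_n$, define
$$\bar\theta(\tau,y)=\mathbb E[\theta(V^n_\tau)\mid X^n_\tau=y],\qquad\xi_\tau=\theta(V^n_\tau)-\bar\theta(\tau,X^n_\tau),$$
$$\alpha(\tau)=\mathbb E[V^n_\tau\cdot\xi_\tau],\qquad\beta(\tau)=\mathbb E|\xi_\tau|^2 .$$
By $(*)$ with $j=n+1$, the function $\bar\theta$ is a quotient of continuous densities with positive denominator. So it is jointly continuous in $(\mu,\tau,y)$, and $\alpha,\beta$ are continuous in $(\mu,\tau)$. We have $|\xi_\tau|\le2$ and $\mathbb E[\xi_\tau\mid X^n_\tau]=0$.

The matrix $\nabla\theta$ is symmetric with $0\le\nabla\theta\le I$. Therefore
$$(v-v')\cdot(\theta(v)-\theta(v'))\ge|\theta(v)-\theta(v')|^2 .$$
Applying this to two copies of $V^n_\tau$ that are conditionally independent given $X^n_\tau$ gives $\alpha\ge\beta$.

**Step 4: the overlap survives.** We claim that there are $c_n,\eta_n^*>0$, independent of the sequence $(\eta_j)$, such that $\eta_{n+1}\le\eta_n^*$ implies
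$$\beta(\tau)\ge c_n\qquad\text{for all }\tau\in J_n\text{ and }\mu\in\mathcal M. \tag{9}$$

Write $\eta=\eta_{n+1}$ and $(\bar X,\bar V)=(\bar X_{s_n},\bar V_{s_n})$. Put
$$\Delta=|X^{n+1}_\tau-\bar X|+|V^{n+1}_\tau-\bar V| .$$
Use (7) at time $s_n$, and (6) on $[s_n,\tau]$, where this process has no kick. Since $H(s_n)\le2\eta$ and $\tau-s_n\le\eta$, we get $\mathbb E\Delta\le C\eta$. So the event $\mathcal A=\{\Delta\le M\eta\}$ has probability at least $1-C/M$.

Condition on everything except $Z_{n+1}$. At $Z_{n+1}=0$, the process $(X^n,V^n)$ equals $(X^{n+1},V^{n+1})$. Moreover,
$$\ell_n:=\tfrac12(s_n-s_{n+1})\le\tau-\tau_{n+1}\le1 .$$
On $\mathcal A$, estimate (8) has three consequences for each $y$ in the ball $B(\bar X,\eta)$.

* The value $z$ of $Z_{n+1}$ giving $X^n_\tau=y$ satisfies $|z|\le M':=2(M+1)/\ell_n$.
* The corresponding velocity is within $(M+2M')\eta$ of $\bar V$.
* The conditional density of $X^n_\tau$ at $y$ is at least $(2\eta)^{-d}\min_{|z|\le M'}\Gamma(z)$.

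The last bound is $c$ times the uniform density on that ball, where $c>0$ depends only on $d$ and $M'$.

Let $U$ be uniform on the unit ball and independent of everything else. Restricting the expectation defining $\beta$ to $\mathcal A$ and to this ball gives
$$\sqrt{\beta/c}\ \ge\ \big\|\theta(\bar V)-\bar\theta(\tau,\bar X+\eta U)\big\|_{L^2}-2\sqrt{C/M}-(M+2M')\eta .$$
For each fixed $U$, the term $\bar\theta(\tau,\bar X+\eta U)$ is a function of $\bar X$. So the norm on the right is at least $\sqrt{D(s_n)}$. Choose $M$, and then $\eta_n^*$, so that each of the other two terms is at most $\frac14\sqrt{D(s_n)}$. This proves (9) with $c_n=cD(s_n)/4$.

We now fix the $\eta_n$ recursively, requiring in addition to Step 1 that
$$\eta_{n+1}\le\eta_n^*,\qquad 2^nd\,\eta_n\le c_n .$$

**Step 5: friction and self-consistency.** For $\tau\in J_n$, the function $a\mapsto2a\alpha-a^2\beta$ is strictly increasing on $[0,1]$ and is at least $ac_n$ there. Hence there is a unique $a(\tau)\in(0,\eta_n]$ with
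$$2a\alpha-a^2\beta=2^nd\,\eta_n^2, \tag{10}$$
and it depends continuously on $(\mu,\tau)$. From now on, $(X,V)$ is the process with kicks
$$k_n=\eta_nZ_n-1_{\{N=n\}}\,a(\tau_n)\,\xi_{\tau_n}.$$
On $\{N=n\}$, its state just before $\tau_n$ is $(X^n_{\tau_n},V^n_{\tau_n})$.

By Step 2, the map $\mu\mapsto(\operatorname{law}X_t)_t$ sends $\mathcal M$ into itself. It is continuous by Step 3, (6) and dominated convergence. Schauder's theorem gives a fixed point, which we use from now on. For it, $F_\mu=F=-\nabla W*\rho$. All kicks occur before $\delta/2$, which proves (c).

**Step 6: conservation laws.** At each fixed time, including zero, the process is almost surely continuous. With (6), this gives narrow continuity of the moments.

The variable $Z_n$ is centred and independent of the state before $\tau_n$. So for $\tau\in J_n$ and bounded $\varphi$,
$$\mathbb E[k_n\varphi(X_\tau)\mid\tau_n=\tau]=-2^{-n}a\,\mathbb E[\xi_\tau\varphi(X^n_\tau)]=0 .$$
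By (10),
$$\mathbb E\big[|V_\tau|^2-|V_{\tau-}|^2\mid\tau_n=\tau\big]=d\eta_n^2-2^{-n}(2a\alpha-a^2\beta)=0 .$$
Apply the chain rule along trajectories, whose jumps are summable, and take expectations. The first identity gives (3). The second gives $\frac d{dt}\frac12\mathbb E|V|^2=\mathbb E[V\cdot F(t,X)]$. Since $W$ is even, the potential energy has the opposite derivative. So the energy is constant.

If $p=3$, the chain rule also gives
$$\partial_t\operatorname{tr}S+\operatorname{div}q^0=2m\cdot F+\nu_t,\qquad q^0=\mathbb E[|V|^2V\delta_X].$$
Here $\nu_\tau=0$ outside the $J_n$, and on $J_n$
$$\nu_\tau=|J_n|^{-1}\,\mathbb E\big[(|V_\tau|^2-|V_{\tau-}|^2)\delta_{X_\tau}\mid\tau_n=\tau\big].$$
Each $\nu_t$ has total mass zero. Also
$$\int_0^\delta\!\!\int(1+|x|)\,d|\nu_t|\,dt\le2\,\mathbb E\Big[(1+\sup|X|)\,\sup|V|\sum_n|k_n|\Big]<\infty .$$
For a standard Gaussian $Z$, define $q^1$ by
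$$\int\psi\cdot dq^1_t=\int\mathbb E\int_0^1\psi(sx+(1-s)Z)\cdot(x-Z)\,ds\;\nu_t(dx).$$
Taking $\psi=\nabla\varphi$ shows that $-\operatorname{div}q^1_t=\nu_t$. The measure $q^1$ is finite. It is absolutely continuous, because $sx+(1-s)Z$ has a density for $s<1$. Likewise $q^0\in L^1$, since $X_t$ has a density by Step 7. Thus (4) holds with $q=q^0+q^1$, proving (a).

**Step 7: continuity and strictness.** Put $b=a(\tau_N)\xi_{\tau_N}/\eta_N$. Then $|b|\le2$, and on $\{N=n\}$ it does not depend on $Z_n$. Translate that Gaussian variable by $b$. This shows that the law of $(X,V)$ is the law of the process with all kicks equal to $\eta_jZ_j$, weighted by
$$\Lambda=\Gamma(Z_N+b)/\Gamma(Z_N).$$
This weight is continuous in any finite collection of the $Z_j$, and $0<\Lambda\le e^{2|Z_N|}$. Near any $t>0$, formula $(*)$ with $j$ large therefore shows that $\rho,m,S$ are continuous and that $\rho>0$.

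For the process with kicks $\eta_iZ_i$, the map $(Z_j,Z_{j+1})\mapsto(X_t,V_t)$ is onto $\mathbb R^{2d}$. To reach a given state, solve backwards to time $\tau_j$. Choose $Z_{j+1}$ to produce the required position there, using (8). Then choose $Z_j$ to produce the required velocity.

So, subject to $Z_j=z(t,y)$, the velocity $V_t$ is a continuous surjective function of $Z_{j+1}$. It follows that $(*)$ is positive for $\phi(v)=(e\cdot v-c)^2$, for every $e\ne0$ and $c\in\mathbb R$. Taking $c=e\cdot m(t,y)/\rho(t,y)$ gives $e\cdot(S-m\otimes m/\rho)e>0$. This proves (b). ∎

## 4. Proof of Theorem 2

Here $F=\nabla G*\rho$. Write $\mathcal U(\rho)=\frac12\iint G\,d\rho\,d\rho$, so that $\mathcal E=\frac12\int\operatorname{tr}S-\mathcal U$. Distances between points are taken on the torus. Near zero, $G-1/(4\pi|x|)$ is smooth. For smooth $\rho$, symmetrization gives
$$\Big|\int\psi\cdot F\,d\rho\Big|\le C\|\nabla\psi\|_\infty(1+\mathcal U(\rho)).$$
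So the force term in the weak formulation is integrable in time whenever $\mathcal U$ is locally bounded.

### Two positive stresses

Fix a smooth nonincreasing $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\delta\le\frac14$, set
$$G^\delta(x)=\frac{\chi(|x|/\delta)}{4\pi|x|},\qquad G_\delta=G-G^\delta .$$
Then $G_\delta$ is smooth and even, with $|\nabla^kG_\delta|\le C_k\delta^{-1-k}$.

For smooth $\rho\ge0$, use the classical Irving–Kirkwood stress
$$P^\delta[\rho](x)=\frac12\int_0^1\!\!\int_{|z|<\delta}|\nabla G^\delta(z)|\,\frac{z\otimes z}{|z|}\,\rho(x+sz)\,\rho(x-(1-s)z)\,dz\,ds .$$
It is smooth and positive semidefinite. Integrating the gradient of a test function along segments gives
$$\operatorname{div}P^\delta[\rho]=\rho\,\nabla G^\delta*\rho,\qquad\int\operatorname{tr}P^\delta[\rho]=\frac12\iint|x-y|\,|\nabla G^\delta(x-y)|\,d\rho\,d\rho. \tag{11}$$

**Lemma 6.** *There is a linear convolution operator $\mathcal P$ with the following property. If $f$ is a smooth vector field on $\mathbb T^3$ with mean zero, and $g\ge|f|$ is smooth, then $\mathcal P(f,g)$ is smooth, symmetric and positive semidefinite, and*
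$$\operatorname{div}\mathcal P(f,g)=f,\qquad\int\operatorname{tr}\mathcal P(f,g)\le C\int g .$$

**Proof.** In $\mathbb R^3$, with $\omega=x/|x|$,
$$\operatorname{div}\big(a(\omega)\,\omega\otimes\omega\,|x|^{-2}\big)=\Big(\int_{S^2}a(\omega)\,\omega\,d\omega\Big)\delta_0 .$$
Take $a=3/(4\pi)$, and then $a=3\omega_j/(4\pi)$ for $j=1,2,3$. Multiply these four kernels by $\chi(4|x|)$.

Every smooth mean-zero field on the torus is the divergence of a smooth symmetric field. So, after adding smooth symmetric corrections, we obtain kernels in $L^1$ with $\operatorname{div}K_0=0$ and $\operatorname{div}K_j=(\delta_0-1)e_j$. Add a large multiple of $I$ to $K_0$. Then $gK_0+\sum f_jK_j\ge0$ for all constants $g\ge|f|$. Set $\mathcal P(f,g)=K_0*g+\sum_jK_j*f_j$. ∎

### The initial layer

**Lemma 7.** *There is a smooth strict subsolution on $(0,\infty)\times\mathbb T^3$ such that, as $t\downarrow0$,*
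$$\rho_t\rightharpoonup\rho_0,\qquad m_t\rightharpoonup\rho_0v_0,\qquad\mathcal U(\rho_t)\to\mathcal U(\rho_0),\qquad\mathcal E(t)\to E_0 .$$

**Proof.** Let $x$ have law $\rho_0$, let $Z$ be an independent standard Gaussian, and put $\lambda(x)=1+|v_0(x)|$. Define
$$\mathcal N_t=\{(x,x'):\ |x-x'|<\sqrt t\,(\lambda(x)+\lambda(x'))\},\qquad\omega(t)=\iint_{\mathcal N_t}\frac{d\rho_0\,d\rho_0}{|x-x'|}.$$
By dominated convergence, $\omega(t)\downarrow0$ as $t\downarrow0$. Choose $b_k\downarrow0$ with $\omega(2b_k)\le4^{-k}$, and set
$$\varepsilon(t)=\sum_{k\ge1}2^{-k}\Big(\sqrt{t^2+b_k^2}-b_k\Big).$$
For $t>0$ this function is smooth, with $0<\varepsilon\le t$ and $\varepsilon''>0$. As $t\downarrow0$, dominated convergence gives $\varepsilon'\to0$ and $t\varepsilon''\to0$. On $[2b_{k+1},2b_k]$ we have $\varepsilon\ge2^{-k-2}t$. Hence $t\omega(t)/\varepsilon(t)\to0$.

Put $\delta(t)=\frac14(t/(1+t))^{1/4}$ and $f_t=\nabla G_{\delta(t)}*\rho_0$, so that $|f_t|\le C(1+t^{-1/2})$. Define
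$$c_t(x)=x+tv_0(x)+\int_0^t(t-s)f_s(x)\,ds,\qquad Y_t=c_t(x)+\varepsilon(t)\lambda(x)Z,$$
$$\rho=\mathbb E[\delta_Y],\qquad m=\mathbb E[\dot Y\delta_Y],\qquad S^0=\mathbb E\big[(\dot Y\otimes\dot Y+\varepsilon\varepsilon''\lambda^2I)\delta_Y\big].$$
These fields are smooth for $t>0$: locally in time, the Gaussian widths $\varepsilon\lambda$ are bounded below and dominate the time derivatives of $c_t$, while $\mathbb E\lambda^2<\infty$. The triple is strict and satisfies the continuity equation. Gaussian integration by parts gives
$$\partial_tm+\operatorname{div}S^0=\mathbb E[f_t(x)\delta_Y].$$
Since $(Y_t,\dot Y_t)\to(x,v_0(x))$ in $L^2$, the data are attained and $\int\operatorname{tr}S^0\to\int|v_0|^2d\rho_0$.

Next consider the potential energy. Let $(x',Y')$ be an independent copy of $(x,Y)$. Given $x$ and $x'$, the difference $Y_t-Y'_t$ is Gaussian, with centre $z=c_t(x)-c_t(x')$ and width $\sigma\ge\varepsilon(\lambda+\lambda')/\sqrt2$. For $t\le1$,
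$$\mathbb E|G(z+\sigma Z)|\le C+\frac C{|z|+\sigma},\qquad|x-x'|\le|z|+Ct(\lambda+\lambda').$$
Thus this expectation is always at most $C(t/\varepsilon)/|x-x'|$. The contribution of $\mathcal N_t$ to $\mathcal U(\rho_t)$ is therefore $O(t\omega/\varepsilon)$, which tends to zero.

Outside $\mathcal N_t$, for small $t$, we have $|z|\ge|x-x'|/2$, so the expectation is at most $C/|x-x'|$. Also $\mathbb EG(z+\sigma Z)\to G(x-x')$ whenever $x\ne x'$. Dominated convergence gives $\mathcal U(\rho_t)\to\mathcal U(\rho_0)$.

For each fixed $\delta$, subtracting the smooth kernel $G_\delta$ shows that $\iint G^\delta d\rho_td\rho_t\to\iint G^\delta d\rho_0d\rho_0$. This limit is small when $\delta$ is small. By (11), it follows that $\int\operatorname{tr}P^{\delta(t)}[\rho_t]\to0$.

The remaining force error is
$$\tilde f=\rho\,\nabla G_{\delta(t)}*\rho-\mathbb E[f_t(x)\delta_Y].$$
It has mean zero because $G_\delta$ is even, and
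$$\|\tilde f\|_{L^1}\le C\delta(t)^{-3}\,\mathbb E|Y_t-x|=O(t^{1/4}).$$
Therefore $S=S^0+P^{\delta(t)}[\rho]+\mathcal P\big(\tilde f,(|\tilde f|^2+t^2)^{1/2}\big)$ has the required properties. ∎

### Lowering the energy

**Lemma 8.** *Let $(\rho,m,S)$ be a smooth strict subsolution. Let $J\Subset(0,\infty)$ be an open interval, let $0\le h\in C_c^\infty(J)$, and let $\epsilon>0$. There is a smooth strict subsolution, unchanged outside $J$, such that at every time:*

* *$\rho$ and $m$ change by at most $\epsilon$ in $L^1$;*
* *$\frac12\int\operatorname{tr}S$ increases by $h(t)$, up to an error of at most $\epsilon$;*
* *$\mathcal U$ increases by $2h(t)$, up to an error of at most $\epsilon$.*

**Proof.** Let $B$ be a smooth radial probability density supported in the unit ball, and let $B_r=r^{-3}B(\cdot/r)$. Define $A>0$ by
$$\frac12\iint\frac{B_r(x)B_r(y)}{4\pi|x-y|}\,dx\,dy=\frac{2A}r .$$
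Choose $\chi_1,\chi_2,\chi_3\in C_c^\infty(J;[0,1])$ equal to one near the supports of $h,\chi_1,\chi_2$, respectively. For a small mass $\mu>0$, put
$$r(t)=\frac{1-\chi_1}{16}+\frac{\chi_1A\mu^2}{h+\epsilon/4}.$$
For small $\mu$, we have $r\le1/16$, and $r',r''$ are bounded uniformly in $\mu$. The function $k=A\mu^2\chi_2^2/r$ satisfies $|k-h|\le\epsilon/4$.

Let $j$ be a smooth mean-zero field with $\operatorname{div}j=1-B_{1/16}$, and let $u=(r'/r)x$ on the support of $B_r$. Set
$$\tilde\rho=\rho+\mu\chi_2(B_r-1),\qquad\tilde m=m+\mu\chi_2'j+\mu\chi_2B_ru,$$
$$S^1=S+\mu\chi_2B_r\,u\otimes u+P^{1/4}[\mu\chi_2B_r].$$
The continuity equation holds, since $r=1/16$ wherever $\chi_2'\ne0$. For small $\mu$, the triple $(\rho-\mu\chi_2,\,m+\mu\chi_2'j,\,S)$ is strict. Adding the clump and a positive semidefinite stress preserves strictness.

Consider the residual
$$f=\tilde\rho\,\nabla G*\tilde\rho-\partial_t\tilde m-\operatorname{div}S^1 .$$
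It is smooth, has mean zero, and vanishes for $t\notin\operatorname{supp}\chi_2$. It is $O(\mu)$ in $L^1$, uniformly in time, for three reasons.

* The singular self-interaction of the clump cancels by (11).
* The other changes in the force are $O(\mu)$, because $\rho$ is smooth and $\nabla G\in L^1$.
* The inertial term $\partial_t(B_ru)+\operatorname{div}(B_ru\otimes u)=(r''/r)xB_r$ is bounded in $L^1$. The terms containing derivatives of $\chi_2$ involve only the fixed field $j$.

Thus $\tilde S=S^1+\mathcal P\big(f,\chi_3(|f|^2+\mu^2)^{1/2}\big)$ gives a strict subsolution. The clump has diameter at most $1/8$, so (11) gives $\int\operatorname{tr}P^{1/4}[\mu\chi_2B_r]=2k$. Hence the kinetic energy increases by $k+O(\mu)$, while $\mathcal U$ increases by $2k+O(\mu)$. Take $\mu$ small. ∎

**Completion of the proof.** Start from Lemma 7. For an integer $n\ge1$, let
$$h(t)=\sqrt{(\mathcal E(t)-E_0)^2+t^2}+nt .$$
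Write $h=\sum_{i\in\mathbb Z}h_i$ with $0\le h_i\in C_c^\infty((2^i,2^{i+2}))$. Apply Lemma 8 successively to all the $h_i$, with $\epsilon=2^i/8$. Each time is affected at most twice. The result is a smooth strict subsolution in which the total error in each estimate is at most $t/4$.

Its energy $\tilde{\mathcal E}$ is at most $\mathcal E-h+t/2<E_0$. Since $h(t)\to0$ as $t\downarrow0$, it still attains the data, and $\mathcal U$ is still continuous at zero.

Add $\frac23(E_0-\tilde{\mathcal E}(t))I$ to the stress. This preserves (3) and strictness, and makes the energy equal to $E_0$. Then $2m\cdot F-\partial_t\operatorname{tr}S$ is smooth with spatial mean zero, so (4) holds with a smooth $q$. Proposition 4 gives the required weak solution.

Changing $n$ changes $2h(t)$ by at least $2t$. The resulting densities therefore have different values of $\mathcal U$ at every positive time. ∎

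## 5. Proof of Theorem 3

Restarting dissipative solutions is a known device; see for example [19]. The incompressible counterpart of this theorem, with an energy inequality, is in [12].

Normalize the mass to one. In this section a *relaxed solution* is a triple with the following properties. The pair $(\rho,m)$ is weakly continuous in time in $L^\gamma\times L^{2\gamma/(\gamma+1)}$, with $\rho\ge0$. The stress $S$ is a bounded measurable family of matrix-valued measures. Finally,
$$\partial_t\rho+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}S=0,\qquad S\ge\frac{m\otimes m}\rho+\kappa\rho^\gamma I. \tag{12}$$
Define
$$\mathcal E=\frac12\int\operatorname{tr}S+\Big(\frac1{\gamma-1}-\frac d2\Big)\int\kappa\rho^\gamma .$$
The constraint in (12) is convex, and $\mathcal E$ is convex because $\gamma\le1+2/d$. Also $\mathcal E\ge E$, with equality exactly when the inequality in (12) is an equality.

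We use the following theorem of Breit, Feireisl and Hofmanová [18]. Every finite-energy datum has a global relaxed solution with
$$S=m\otimes m/\rho+\kappa\rho^\gamma I+R_v+R_pI,\qquad R_v\ge0,\quad R_p\ge0,$$
$$E(t)+\frac12\int\operatorname{tr}R_v+\frac1{\gamma-1}\int R_p\le E_0\quad\text{for a.e. }t .$$
Here $R_v$ and $R_p$ collect the oscillation and concentration defects. In our range of $\gamma$, this implies $\mathcal E\le E_0$.

**An energy gap.** Take such a solution, and let $T_*$ be maximal with $E=E_0$ almost everywhere on $(0,T_*)$. On that interval it is a weak solution. Suppose $T_*<\infty$, and translate $T_*$ to zero.

There are times $t_n\downarrow0$ with $E(t_n)<E_0$. Follow the solution until $t_n$, and then restart from $(\rho,m)(t_n)$ using [18]. Average these relaxed solutions with weights $2^{-n}$. The average has the same value at time zero, and for almost every $t>0$,
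$$\mathcal E(t)\le E_0-\sum_{t_n<t}2^{-n}(E_0-E(t_n))\le E_0-3g(t).$$
Here $g:(0,\infty)\to(0,1]$ is a suitable continuous nondecreasing function.

**Smoothing in space.** Let $\varepsilon''=g(t)e^{-t}/d$, with $\varepsilon(0)=\varepsilon'(0)=0$. For a standard Gaussian $Z$, replace the triple by the expectation of
$$\Big(\rho,\ \ m+\varepsilon'\rho Z,\ \ S+\varepsilon'(m\otimes Z+Z\otimes m)+\varepsilon'^2\rho\,Z\otimes Z+\varepsilon\varepsilon''\rho I\Big)(t,x-\varepsilon Z).$$
Gaussian integration by parts and convexity show that (12) still holds. The energy increases by at most $\frac d2(\varepsilon'^2+\varepsilon\varepsilon'')\le g$. For $t>0$, the new $\rho$ and $m$ are continuous and $\rho>0$. The new $S$ and its spatial derivatives are locally bounded.

**Smoothing in time.** Take a locally finite smooth partition of unity $\chi_k$ on $(0,\infty)$, with compact supports. Let $\phi_k$ be even nonnegative mollifiers at scales $\delta_k$. Let $K_k$ be the compactly supported function whose second derivative is $\phi_k$ minus the Dirac mass at zero. Then $\|K_k\|_{W^{1,1}}=O(\delta_k)$. Put $A=\sum_kK_k*_t(\chi_kS)$, and add
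$$(\operatorname{div}\operatorname{div}A,\ -\partial_t\operatorname{div}A,\ \partial_t^2A)$$
to the triple. Both equations in (12) are preserved. The new stress is $\sum_k\phi_k*_t(\chi_kS)$, which is continuous.

The changes in $\rho$ and $m$ are continuous, and are locally uniformly small when the $\delta_k$ are small. Before this step, both the lower bound for $S$ and the upper bound for $\int\operatorname{tr}S$ were continuous functions. We can therefore choose the $\delta_k$ so that $\rho$ and $m$ change by at most $t$, and so that the new triple satisfies
$$\rho>0,\qquad S>\frac{m\otimes m}\rho+\kappa\rho^\gamma I-\frac gdI,\qquad\mathcal E\le E_0-g .$$

Finally, add $\frac2d(E_0-\mathcal E(t))I$ to $S$. Now $\mathcal E=E_0$, and $(\rho,m,S-\kappa\rho^\gamma I)$ is continuous and strict. The weak limits of $\rho$ and $m$ at time zero are unchanged. Proposition 4(a), with $q=0$, gives a weak solution after $T_*$ with $E=E_0$ almost everywhere. Joining it to the solution on $[0,T_*]$ completes the proof. ∎

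## References

1. R. Hynd, *A trajectory map for the pressureless Euler equations*, arXiv:1902.04197.
2. W. E, Yu. Rykov, Ya. Sinai, *Generalized variational principles, global weak solutions and behavior with random initial data for systems of conservation laws arising in adhesion particle dynamics*, Comm. Math. Phys. 177 (1996).
3. Y. Brenier, E. Grenier, *Sticky particles and scalar conservation laws*, SIAM J. Numer. Anal. 35 (1998).
4. Y. Brenier, W. Gangbo, G. Savaré, M. Westdickenberg, *Sticky particle dynamics with interactions*, J. Math. Pures Appl. 99 (2013).
5. A. Bressan, T. Nguyen, *Non-existence and non-uniqueness for multidimensional sticky particle systems*, Kinet. Relat. Models 7 (2014).
6. F. Cavalletti, M. Sedjro, M. Westdickenberg, *A variational time discretization for compressible Euler equations*, Trans. Amer. Math. Soc. 371 (2019).
7. S. Bianchini, S. Daneri, *On the sticky particle solutions to the multi-dimensional pressureless Euler equations*, arXiv:2004.06557.
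8. J. A. Carrillo, E. Feireisl, P. Gwiazda, A. Świerczewska-Gwiazda, *Weak solutions for Euler systems with non-local interactions*, arXiv:1512.03116.
9. E. Tadmor, D. Wei, *A variational representation of weak solutions for the pressureless Euler–Poisson equations*, arXiv:1102.5579.
10. R. M. Chen, A. Vasseur, C. Yu, *Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics*, Adv. Math. 393 (2021).
11. D. W. Boutros, S. Markfelder, *Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data*, arXiv:2606.14308.
12. *Global existence of admissible weak solutions for the incompressible Euler equations*, arXiv:2612.15427.
13. P. Gwiazda, D. N. Reynolds, A. Świerczewska-Gwiazda, J. Woźnicki, *Weak-strong stability and uniqueness of measure-valued solutions to (nonlocal) pressureless Euler-type systems*, arXiv:2611.34227.
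14. C. De Lellis, L. Székelyhidi Jr., *On admissibility criteria for weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 195 (2010).
15. L. Székelyhidi Jr., E. Wiedemann, *Young measures generated by ideal incompressible fluid flows*, Arch. Ration. Mech. Anal. 206 (2012).
16. B. Gebhard, J. J. Kolumbán, *On bounded two-dimensional globally dissipative Euler flows*, arXiv:2109.14495.
17. S. Markfelder, *A new convex integration approach for the compressible Euler equations and failure of the local maximal dissipation criterion*, Nonlinearity 37 (2024).
18. D. Breit, E. Feireisl, M. Hofmanová, *Solution semiflow to the isentropic Euler system*, Arch. Ration. Mech. Anal. 235 (2020).
19. E. Feireisl, A. Jüngel, M. Lukáčová-Medviďová, *Maximal dissipation and well-posedness of the Euler system of gas dynamics*, arXiv:2501.05134.
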